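\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\topp}{top}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Spectral gap estimates for a random tuple]
{Spectral gap estimates for a random tuple in a compact Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact connected simple Lie group and let $\varepsilon>0$. We prove that, for $n$ large in terms of $G$ and $\varepsilon$, almost every $n$-tuple in $G$ has spectral gap $\gg(\log\lambda)^{-\varepsilon}$ up to frequency $\lambda$. We also prove that $O((\log\log\lambda)^2)$ random elements have, with high probability, a uniform gap up to frequency $\lambda$. Both are partial results towards the conjecture of Gamburd, Jakobson and Sarnak.
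\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact connected Lie group with simple Lie algebra, equipped with a bi-invariant Riemannian metric and the Haar probability measure. The \emph{frequency} $|\pi|$ of an irreducible unitary representation $\pi$ is the square root of its Casimir eigenvalue. For $t=(t_1,\dots,t_n)\in G^n$, put
$$\gamma_t(\pi):=\min_{\|v\|=1}\frac1n\sum_{j=1}^n\|\pi(t_j)v-v\|^2,
\qquad
\gamma_t(\lambda):=\min_{0<|\pi|\le\lambda}\gamma_t(\pi),$$
an empty minimum being $4$. The tuple $t$ \emph{has a spectral gap} if $\inf_\lambda\gamma_t(\lambda)>0$. A lower bound for $\gamma_t(\lambda)$ controls how fast random words in $t$ equidistribute at the scale $1/\lambda$.

Tuples with algebraic entries are well understood. After the arithmetic examples (see for example \cite{LPS86}), Bourgain and Gamburd \cite{BG08,BG12} proved that such a tuple in $\SU(d)$ has a spectral gap whenever it generates a dense subgroup. Benoist and de Saxc\'e \cite{BdS16} extended this to every $G$.

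Much less is known for random tuples. Gamburd, Jakobson and Sarnak \cite{GJS99} conjectured that almost every $t\in\SU(2)^n$, $n\ge2$, has a spectral gap. For a zero--one law when $n\geq 3$, see \cite{Fis06}. For a Diophantine estimate which holds almost everywhere, but is too weak for the method of \cite{BG08}, see \cite{KR01}. To our knowledge, the best published bound for a random tuple is the one which holds for all tuples generating a dense subgroup. Improving on Dolgopyat \cite{Dol02}, Varj\'u \cite[Theorem 6]{Var13} proved for these tuples that
\begin{equation}\label{equ:varju}
\gamma_t(\lambda)\ge c_t(\log\lambda)^{-A(G)}\qquad(\lambda\ge2),
\end{equation}
where $c_t>0$, $1<A(G)\le2$ and $A(\SU(2))=2$.

We do not prove the conjecture. We approach it from two sides: with a fixed number of generators we obtain a nearly constant gap, and with a nearly constant number of generators we obtain a fixed gap.

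\begin{theorem*}
Let $G$ be a compact connected simple Lie group of dimension $m$.
\begin{enumerate}
\item Let $n\ge16m+3$ and $\alpha:=5\log(15m)/\log(n/4)$. For almost every $t\in G^n$ there is $c_t>0$ such that
$$\gamma_t(\lambda)\ge c_t(\log\lambda)^{-\alpha}\qquad\text{for all }\lambda\ge2 .$$
\item Let $0<\varepsilon<1$. There is $c=c(G,\varepsilon)>0$ such that, for all large $n$, the inequality
$$\gamma_t\bigl(\exp\exp(c\sqrt n)\bigr)\ge2-2\varepsilon$$
holds for all $t\in G^n$ outside a set of measure at most $e^{-cn}$.
\end{enumerate}
\end{theorem*}

The exponent $\alpha$ in (1) tends to $0$ as $n\to\infty$, whereas the exponent in (\ref{equ:varju}) always exceeds $1$. The closest earlier result to (2) is the theorem of Alon and Roichman \cite{AR94}. Its proof by matrix concentration \cite{AW02,LR04} applies to compact groups (see \cite{DS23}) and reaches the frequency $\exp(cn)$. Thus (2) lowers the number of random generators which suffice at frequency $\lambda$ from $O(\log\lambda)$ to $O((\log\log\lambda)^2)$.

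Section \ref{section:main} contains the proof. In Section \ref{section:application}, we apply the theorem to the equidistribution of random words and to random quantum gates.

\section{The proof of the main theorem}\label{section:main}

Both parts are proved by induction on the frequency. For (1), a gap at low frequencies forces the word map of a random word to be a submersion, with a failure probability whose exponent is proportional to $n$. Varying $t$ then gives a gap at much higher frequencies. For (2), a gap at low frequencies leaves few large eigenvalues at the next ones, and a new random generator hardly raises them.

Let $\g$ be the Lie algebra of $G$; note that $m\ge3$. We write $gy$ for $\Ad(g)y$, $B(r)$ for the closed ball of radius $r$ about $1$, and $\|f\|$ for the norm of $f\in L^2(G)$. We use the standard estimates
\begin{equation}\label{equ:weyl}
\dim\pi\gg_G|\pi|,\qquad
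\sum_{|\pi|\le x}\dim\pi\ll_G x^m\ \ (x\geq1),\qquad
\|\pi(g)-1\|\le|\pi|\,d(g,1).
\end{equation}
Let $w_R$ be the product of $R$ independent random letters in the free group on $a_1,\dots,a_n$. Each letter is $1$ with probability $1/2$ and is otherwise uniform among the $a_j^{\pm1}$. Then $w_R(t)$ has law $\mu_t^{*R}$, where
$$\mu_t:=\frac12\delta_1+\frac1{4n}\sum_j\bigl(\delta_{t_j}+\delta_{t_j^{-1}}\bigr).$$
The operator $\pi(\mu_t)$ is positive semidefinite, of norm $1-\gamma_t(\pi)/4$.

Give $\g^n$ the Euclidean norm $\|X\|^2=\frac1n\sum_j|X_j|^2$. For a word $w$, define $D_w=D_w(t):\g^n\to\g$ by
$$D_wX:=\frac{d}{ds}\Big|_{s=0}w\bigl(e^{sX_1}t_1,\dots,e^{sX_n}t_n\bigr)\,w(t)^{-1}.$$
We have $D_{a_j}X=X_j$ and $D_{vw}=D_v+\Ad(v(t))D_w$. In particular $\|D_w\|\le R\sqrt n$ if $w$ has length at most $R$. Let
$$\sigma(w,t):=\min_{u\in\g,\ |u|=1}\|D_w^*u\|,\qquad
H_t:=\Bigl\{X\in\g^n:\sum_j(t_j^{-1}X_j-X_j)=0\Bigr\}.$$
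The subspace $H_t$ has dimension at least $m(n-1)$.

Fix $t$ and $X$. By the cocycle relation, for each $y\in\g$ the formula
$$(\rho_y(w)f)(g):=e^{i\langle D_wX,\,gy\rangle}f(w(t)^{-1}g)$$
defines a unitary representation of the free group on $L^2(G)$. Put
$$E_y(f):=\Bigl(\frac1n\sum_j\|\rho_y(a_j)f-f\|^2\Bigr)^{1/2}.$$
Suppose $\gamma_t(\Lambda)\ge\gamma>0$. Splitting a Lipschitz function $f$ into its components of frequency $\le\Lambda$ and $>\Lambda$, we get
\begin{equation}\label{equ:poincare}
\Bigl\|f-\int f\Bigr\|\le\frac{E_0(f)}{\sqrt\gamma}+\frac{\|\nabla f\|}{\Lambda}.
\end{equation}

The first lemma transfers the gap to $\rho_u$. It is a version, local in frequency, of a theorem of Lindenstrauss and Varj\'u \cite{LV16} on Euclidean isometries, and the idea of multiplying almost invariant functions is theirs. What matters here is that the constant does not depend on $n$.

\begin{lemma}\label{lemma:twist}
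Put $\eta:=1/(100m^2)$. Suppose $0<\gamma\le1/n$ and $\gamma_t(\Lambda)\ge\gamma$. Let $X\in H_t$ with $\|X\|\ge1$, and let $u\in\g$ be a unit vector. Then every Lipschitz function $f$ with $\|\nabla f\|\le\eta\Lambda\|f\|$ satisfies $E_u(f)\ge\eta\sqrt\gamma\,\|f\|$.
\end{lemma}

\begin{proof}
Assume $\|f\|=1$ and $E_u(f)<\eta\sqrt\gamma$. Since $E_0(|f|)\le E_u(f)$, by (\ref{equ:poincare}) the function $|f|$ is within $2\eta$ of its mean. Hence $\||f|-1\|\le4\eta$. Let $\tilde f:=f/\max(1,|f|)$. The map $z\mapsto z/\max(1,|z|)$ is $1$-Lipschitz and commutes with rotations of $\mathbb C$, so
$$|\tilde f|\le1,\quad\|1-|\tilde f|\|\le4\eta,\quad
E_u(\tilde f)\le\eta\sqrt\gamma,\quad\|\nabla\tilde f\|\le\eta\Lambda .$$

Put $\theta:=1/(10m)$ and $r:=\theta\sqrt\gamma$. The function $h\mapsto|u-hu|^2$ on the connected group $G$ vanishes at $1$ and has mean $2$. Hence we can choose $h$ such that $y:=u-hu$ satisfies $|y|\,\|X\|=r$. Define
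$$F(g):=\tilde f(g)\,\overline{\tilde f(gh)}.$$
Then $(\rho_y(a_j)F)(g)=(\rho_u(a_j)\tilde f)(g)\,\overline{(\rho_u(a_j)\tilde f)(gh)}$. Therefore
$$|F|\le1,\quad\|1-|F|\|\le8\eta,\quad
E_y(F)\le2\eta\sqrt\gamma,\quad\|\nabla F\|\le2\eta\Lambda .$$

Let $\ell_j(g):=\langle X_j,gy\rangle$. Since $|\ell_j|\le|X_j||y|$, $n\gamma\le 1$ and $\g$ is irreducible, we have
\begin{equation}\label{equ:ell}
\frac1n\sum_j\sup\ell_j^2\le r^2,\qquad
\sup|\ell_j|\le r\sqrt n\le\theta,\qquad
\frac1n\sum_j\int\ell_j^2=\frac{r^2}m .
\end{equation}
It follows that $E_0(F)\le E_y(F)+r$. By (\ref{equ:poincare}), the mean $z$ of $F$ satisfies $\|F-z\|\le4\eta+\theta$. Hence $|z|\ge1-12\eta-\theta\ge3/4$.

We now estimate in two ways the sum
$$I:=\frac1n\sum_j\int(\rho_y(a_j)F-F)\,\ell_j .$$
By Cauchy--Schwarz, $|I|\le2\eta\sqrt\gamma\,r$. On the other hand, with $F_j(g):=F(t_j^{-1}g)$, we have
$$\rho_y(a_j)F-F=(F_j-F)+(e^{i\ell_j}-1)F_j .$$
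The first term contributes nothing to $I$, because $X\in H_t$ gives
$$\sum_j\int(F_j-F)\ell_j=\int F(g)\Bigl\langle\sum_j(t_j^{-1}X_j-X_j),\,gy\Bigr\rangle dg=0 .$$
Moreover
$$\bigl|(e^{i\ell_j}-1)F_j\ell_j-iz\ell_j^2\bigr|\le\ell_j^2|F_j-z|+\tfrac12|\ell_j|^3 .$$
By (\ref{equ:ell}), we obtain
$$|I|\ge r^2\Bigl(\frac3{4m}-4\eta-\frac32\theta\Bigr)\ge\frac{r^2}{2m}.$$
The two estimates give $\theta\le4m\eta$, which is false.
\end{proof}

Put $A:=8m/\eta^2=8\cdot10^4m^5$. In the next two lemmas and in the proof of (1), $\delta>0$ is small in terms of $G$ and $n$, and implied constants depend only on $G$ and $n$.

\begin{lemma}\label{lemma:derivative}
Suppose $0<\gamma\le1/n$, $\gamma_t(\delta^{-3})\ge\gamma$ and
$$An\gamma^{-1}\log(1/\delta)\le R\le\delta^{-1/2}.$$
Then $\PP\bigl(\sigma(w_R,t)\le\delta\bigr)\le\delta^{m(n-3)}$.
\end{lemma}

\begin{proof}
Fix a subspace $H\subset H_t$ of dimension $N:=m(n-1)$. Let $u\in\g$ be a unit vector and let $X\in H$ with $1\le\|X\|\le1/\delta$. Put $T:=\EE\,\rho_u(w_1)$ and
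$$f_k(g):=(T^k1)(g)=\EE\,e^{i\langle D_{w_k}X,\,gu\rangle}.$$
Since $0\le T\le1$, we have
\begin{equation}\label{equ:decay}
\|f_{k+1}\|^2\le\langle Tf_k,f_k\rangle=\|f_k\|^2-\tfrac14E_u(f_k)^2 .
\end{equation}

We first show that $\|f_R\|\le\delta^N$. Otherwise $\|f_k\|>\delta^N$ for all $k\le R$. For these $k$ we have $|D_{w_k}X|\le\sqrt n\,\delta^{-3/2}$, so $\|\Delta^Nf_k\|\ll\delta^{-3N}$, where $\Delta$ is the Laplacian. By H\"older's inequality in the spectral expansion,
$$\frac{\|\nabla f_k\|}{\|f_k\|}\le\Bigl(\frac{\|\Delta^Nf_k\|}{\|f_k\|}\Bigr)^{1/(2N)}\ll\delta^{-2}.$$
This is at most $\eta\delta^{-3}$, so Lemma \ref{lemma:twist} applies to each $f_k$. By (\ref{equ:decay}),
$$\|f_R\|\le\exp(-\eta^2\gamma R/8)\le\delta^{mn},$$
a contradiction.

Esseen's inequality (see \cite[Lemma 7.17]{TV06}) states that any random vector $Z$ in $H$ satisfies
$$\PP(\|Z\|\le2\delta)\ll\delta^N\int_{X\in H,\ \|X\|\le1/\delta}\bigl|\EE\,e^{i\langle Z,X\rangle}\bigr|\,dX .$$
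We apply it to the projection of $D_{w_R}^*(gu)$ to $H$, whose characteristic function at $X$ is $f_R(g)$. We then integrate over $g\in G$, using the trivial bound when $\|X\|<1$. This gives
$$\int_G\PP\bigl(\|D_{w_R}^*(gu)\|\le2\delta\bigr)\,dg\ll\delta^N .$$
Averaging over the unit sphere of $\g$, we get $\int\PP(\|D_{w_R}^*u\|\le2\delta)\,du\ll\delta^N$.

If $\sigma(w_R,t)\le\delta$, then $\|D_{w_R}^*u\|\le2\delta$ on a spherical cap of radius $\delta^2$, because $\|D_{w_R}\|\le\sqrt n\,\delta^{-1/2}$. This cap has measure $\gg\delta^{2m-2}$. Therefore
$$\PP(\sigma(w_R,t)\le\delta)\ll\delta^{N-2m+2}=\delta^{m(n-3)+2}.\qedhere$$
\end{proof}

\begin{lemma}\label{lemma:submersion}
Let $w$ be a word of length at most $\delta^{-1/2}$ and let $\lambda\ge1$. The set of $t\in G^n$ with $\sigma(w,t)\ge\delta$ and $w(t)\in B(1/\lambda)$ has measure $\ll\lambda^{-m}\delta^{-3m}$.
\end{lemma}

\begin{proof}
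Let $r:=c\delta^2$, where $c=c(G,n)>0$ is small. Cover the set by $O(r^{-mn})$ charts $\{e^Xt:\|X\|\le r\}$ whose centres $t$ satisfy $\sigma(w,t)\ge\delta$. On such a chart $w(e^Xt)w(t)^{-1}$ is close to $1$, so we may define
$$\Phi(X):=\log\bigl(w(e^Xt)w(t)^{-1}\bigr)\in\g .$$
Since $w$ is a product of at most $\delta^{-1/2}$ factors, the second derivatives of $\Phi$ are $O(1/\delta)$. Hence $\|d\Phi(X)-D_w(t)\|\le\delta/2$ for $\|X\|\le r$.

The space $W:=(\ker D_w(t))^\perp$ has dimension $m$, and $|D_w(t)Y|\ge\delta\|Y\|$ for $Y\in W$. Therefore
$$|\Phi(X)-\Phi(X')|\ge\tfrac12\delta\|X-X'\|\qquad\text{if }X-X'\in W .$$
So in each coset of $W$, the points of the chart with $w(e^Xt)\in B(1/\lambda)$ form a set of diameter $O(1/(\lambda\delta))$. By Fubini's theorem, each chart contributes $O((\lambda\delta)^{-m}r^{mn-m})$. Summing over the charts gives the lemma.
\end{proof}

The next two lemmas are used for (2). For $0\le k\le n$, put
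$$S_k(\pi):=\frac12\sum_{j=1}^k\bigl(\pi(t_j)+\pi(t_j)^*\bigr).$$
Let $\topp(S)$ denote the largest eigenvalue of $S$. Then $\gamma_t(\pi)=2-2\topp(S_n(\pi))/n$.

\begin{lemma}\label{lemma:density}
There is $C_0=C_0(G)$ with the following property. Suppose $\log\Lambda\ge C_0\sqrt n$, $0\le L\le n$, and $\topp(S_n(\pi'))\le L$ whenever $0<|\pi'|\le\Lambda$. Then, for $|\pi|>\Lambda$ and $0\le k\le n$, the proportion of eigenvalues of $S_k(\pi)$ which exceed $L+\sqrt n$ is at most $\Lambda^{-1/(5\sqrt n)}$.
\end{lemma}

\begin{proof}
In this proof all constants depend only on $G$. We first majorize the character $\chi_\pi$ by a function of low frequency.

Let $\pi_p$ be the fundamental representations of the universal cover of $G$, with highest weights $\omega_p$ and unit highest weight vectors $e_p$. Put $\varphi_p(g):=\langle\pi_p(g)e_p,e_p\rangle$; the functions $|\varphi_p|$ descend to $G$. Let $\sum_pb_p\omega_p$ be the highest weight of $\pi$. The corresponding matrix coefficient of $\pi$ is $\prod_p\varphi_p^{b_p}$, and by Schur's lemma its average over conjugations is $\chi_\pi/\dim\pi$.

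Choose $p$ with $b_p$ maximal, so that $b_p\gg\Lambda$. Let $b:=\lfloor c\Lambda\rfloor$ with $c>0$ small, and let $\tau$ be the representation of highest weight $b\omega_p$. Then $2b\le b_p$, and all constituents of $\tau\otimes\tau^*$ are representations of $G$ of frequency at most $\Lambda$. We have
$$\frac{|\chi_\pi(g)|}{\dim\pi}\le\psi(g):=\int_G|\varphi_p(x^{-1}gx)|^{2b}\,dx .$$
The function $\psi$ is central and positive definite, and $\psi(1)=1$. Hence it is a convex combination of the normalized characters of the constituents of $\tau\otimes\tau^*$. The trivial character has coefficient $\int|\varphi_p|^{2b}=1/\dim\tau\ll1/\Lambda$. Therefore, with $q:=(n+L)/(2n)\in[1/2,1]$,
$$\int\psi\,d\mu_t^{*R}\le q^R+O(1/\Lambda)\qquad(R\geq 1).$$

The positive semidefinite operator $(n+S_k(\pi))/(2n)$ equals $\pi(\nu)$ for a measure $\nu$ with $0\le\nu\le\mu_t$. If $\vartheta$ is the proportion in question, then
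$$\vartheta\Bigl(q+\frac1{2\sqrt n}\Bigr)^R\le\frac{\tr\pi(\nu)^R}{\dim\pi}
\le\int\psi\,d\mu_t^{*R}.$$
Take $R=\lfloor\log\Lambda\rfloor$. We get
$$\vartheta\le\Bigl(1+\frac1{2\sqrt n}\Bigr)^{-R}+O(2^R/\Lambda)
\le e^{-R/(3\sqrt n)}+O(\Lambda^{-3/10}).$$
This is at most $\Lambda^{-1/(5\sqrt n)}$ if $C_0$ is large.
\end{proof}

The following lemma applies the method of Ahlswede and Winter \cite{AW02} to the span of the large eigenvalues only. It uses the Golden--Thompson inequality $\tr e^{S+Y}\le\tr(e^Se^Y)$ for Hermitian matrices $S,Y$.

\begin{lemma}\label{lemma:outlier}
Let $\pi$ be a nontrivial irreducible representation of dimension $d$, and let $L\ge0$ and $s,x>0$. Let $\mathcal A$ be the set of $t\in G^n$ such that, for every $k<n$, at most $e^{-s}d$ eigenvalues of $S_k(\pi)$ exceed $L+\sqrt n$. Then the set of $t\in\mathcal A$ with $\topp(S_n(\pi))>L+4\sqrt n+x$ has measure at most $4^nde^{-sx}$.
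\end{lemma}

\begin{proof}
Let $\mathcal A_k$ be the set of $t$ for which the condition holds for $S_0,\dots,S_{k-1}$. It depends only on $t_1,\dots,t_{k-1}$, and $\mathcal A_n=\mathcal A$. Put
$$I_k:=\int_{\mathcal A_k}\tr e^{sS_k}\,dt,\qquad I_0=d .$$

Fix $t_1,\dots,t_{k-1}$ satisfying the conditions of $\mathcal A_k$, and let $\EE$ denote the mean over $t_k$. Write $S:=S_{k-1}$, $U:=\pi(t_k)$ and $Y:=(U+U^*)/2$. Let $P$ be the spectral projection of $S$ for the eigenvalues above $L+\sqrt n$, and let $Q:=1-P$. As $\|Y\|\le1$, we have $PYQ+QYP\le n^{-1/2}P+n^{1/2}Q$. Hence
$$S+Y\le P(S+Y+n^{-1/2})P+(L+2\sqrt n+1)Q .$$
Put $J:=de^{s(L+2\sqrt n+1)}$. The function $\tr\exp$ is monotone, so the Golden--Thompson inequality on the range of $P$ gives
$$\tr e^{s(S+Y)}\le e^{s/\sqrt n}\tr\bigl(Pe^{sS}e^{sPYP}\bigr)+J .$$

Let $V:=PUP$. We have $\EE Y=0$ and $(PYP)^2\le(VV^*+V^*V)/2$. By Schur's lemma,
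$$\EE\,VV^*=\EE\,V^*V=\frac{\tr P}{d}P\le e^{-s}P .$$
Since $e^{sz}\le1+sz+e^sz^2$ for $z\in[-1,1]$, it follows that $\EE\,e^{sPYP}\le2$. Therefore $I_k\le2e^{s/\sqrt n}I_{k-1}+J$, and
$$I_n\le(n+1)2^ne^{s\sqrt n}J\le4^nde^{s(L+4\sqrt n)}.$$
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of the main theorem]
(1) Let $\lambda$ be large in terms of $G$ and $n$, and put $\delta:=\lambda^{-1/(n-3)}$. Let $\delta^{1/4}\le\gamma\le1/n$ and
$$\Omega:=\{t\in G^n:\gamma_t(\delta^{-3})\ge\gamma\}.$$
We claim:

\emph{For all $t\in\Omega$ outside a set of measure at most $\delta$, every $\pi$ with $\lambda/2<|\pi|\le\lambda$ satisfies $\gamma_t(\pi)\ge\gamma/(4A)$.}

We first deduce (1) from the claim. Apply it to $\lambda=2^j$ and to every power $\gamma$ of $1/2$ in the allowed range; there are at most $j$ such powers. The series $\sum_jj\,2^{-j/(n-3)}$ converges. By the Borel--Cantelli lemma, almost every $t$ lies in only finitely many of the exceptional sets. It is classical that almost every $t$ also generates a dense subgroup of $G$. Fix a $t$ with both properties, and put
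$$\beta(\lambda):=\min(1/n,\gamma_t(\lambda)).$$
This function is positive and nonincreasing.

For $\lambda=2^j$, let $\gamma$ be the largest power of $1/2$ not exceeding $\beta(\delta^{-3})$. By (\ref{equ:varju}), we have $\gamma\ge\delta^{1/4}$ when $j$ is large. Hence, for all large $j$,
$$\gamma_t(\pi)\ge\frac{\beta(2^{3j/(n-3)})}{8A}\qquad\text{if }2^{j-1}<|\pi|\le2^j .$$
Since $3/(n-3)<4/n$, there is $\lambda_1\ge2$ such that
$$\beta(\lambda)\ge\frac{\beta(\lambda^{4/n})}{8A}\qquad\text{for all }\lambda\ge\lambda_1 .$$
We iterate this until the argument drops below $\lambda_1$, which takes at most $\log\log\lambda/\log(n/4)+O(1)$ steps. As $8A=64\cdot10^4m^5\le(15m)^5$, we get $\beta(\lambda)\ge c_t(\log\lambda)^{-\alpha}$.

It remains to prove the claim. Choose an even integer $R$ with
$$An\gamma^{-1}\log(1/\delta)\le R\le2An\gamma^{-1}\log(1/\delta).$$
Then $R\le\delta^{-1/2}$ and $R\le4A\gamma^{-1}\log\lambda$. Separate the pairs $(w_R,t)$ according to whether $\sigma(w_R,t)\le\delta$. By Lemmas \ref{lemma:derivative} and \ref{lemma:submersion},
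$$\int_\Omega\mu_t^{*R}(B(1/\lambda))\,dt\ll\delta^{m(n-3)}+\lambda^{-m}\delta^{-3m}\ll\lambda^{-m}\delta^{-3m}.$$
So, outside a subset of $\Omega$ of measure $O(\delta^m)\le\delta$, we have
\begin{equation}\label{equ:return}
\mu_t^{*R}(B(1/\lambda))\le\lambda^{-m}\delta^{-4m}.
\end{equation}

We conclude by the multiplicity argument of Sarnak and Xue \cite{SX91}, as in \cite{GJS99}. Let $\phi$ be the uniform probability density on $B(1/(2\lambda))$, and let $\lambda/2<|\pi|\le\lambda$. By (\ref{equ:weyl}), $\|\pi(\phi)-1\|\le1/2$. Plancherel's formula and the symmetry of $\mu_t$ give
$$\frac{\dim\pi}4\Bigl(1-\frac{\gamma_t(\pi)}4\Bigr)^R\le\|\mu_t^{*R/2}*\phi\|^2
\le\frac{\mu_t^{*R}(B(1/\lambda))}{\vol B(1/(2\lambda))}.$$
Since $n-3\ge16m$, we have $\delta^{-4m}\le\lambda^{1/4}$. By (\ref{equ:weyl}) and (\ref{equ:return}), it follows that $(1-\gamma_t(\pi)/4)^R\le\lambda^{-1/2}$. We may assume $\gamma_t(\pi)\le2$, and then $1-\gamma_t(\pi)/4\ge e^{-\gamma_t(\pi)/2}$. Therefore
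$$\gamma_t(\pi)\ge\frac{\log\lambda}R\ge\frac\gamma{4A},$$
which is the claim.

(2) The induction starts from the Alon--Roichman bound. Let $\pi$ be nontrivial and let $0<s\le1$. Each summand $Y$ of $S_n(\pi)$ has mean $0$ and norm at most $1$, so $\EE\,e^{sY}\le1+s^2$. By the Golden--Thompson inequality,
$$\EE\tr e^{sS_n(\pi)}\le e^{ns^2}\dim\pi .$$
With $s=\varepsilon/4$, we see that $\topp(S_n(\pi))>\varepsilon n/2$ on a set of measure at most $e^{-\varepsilon^2n/16}\dim\pi$.

Put $M:=5(2m+2+45m\varepsilon^{-2})$ and
$$\Lambda_j:=\exp\Bigl(\frac{2^j\varepsilon^2n}{32m}\Bigr),\qquad
L_j:=\frac{\varepsilon n}2+j(M+4)\sqrt n .$$
Let $\Omega_j$ be the set of $t$ such that $\topp(S_n(\pi))\le L_j$ whenever $0<|\pi|\le\Lambda_j$. By (\ref{equ:weyl}), the complement of $\Omega_0$ has measure $\ll_Ge^{-\varepsilon^2n/32}$.

Let $n$ be large, so that $\log\Lambda_0\ge C_0\sqrt n$, and suppose $L_j\le n$. Let $\Lambda_j<|\pi|\le\Lambda_{j+1}=\Lambda_j^2$. Apply Lemma \ref{lemma:outlier} with
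$$L=L_j,\qquad s=\frac{\log\Lambda_j}{5\sqrt n},\qquad x=M\sqrt n .$$
By Lemma \ref{lemma:density}, the set $\mathcal A$ contains $\Omega_j$. Note that $4^n\le\Lambda_j^{45m/\varepsilon^2}$. Summing over $\pi$ with the help of (\ref{equ:weyl}), we get
$$\vol(\Omega_j\setminus\Omega_{j+1})\le4^n\Lambda_j^{2m+1}\Lambda_j^{-M/5}\le\Lambda_j^{-1}.$$

Now take $j:=\lfloor\varepsilon\sqrt n/(2M+8)\rfloor$. For a suitable $c>0$ and all large $n$, the complement of $\Omega_j$ has measure at most $e^{-cn}$, and $\Lambda_j\ge\exp\exp(c\sqrt n)$. Since $L_j\le\varepsilon n$, we have $\gamma_t(\Lambda_j)\ge2-2\varepsilon$ on $\Omega_j$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item The proof of (1) loses the factor $8A$ each time $\log\lambda$ is multiplied by $n/4$. This loss is the reason why the argument falls short of the conjecture.
\item The constants have not been optimized. We get $\alpha<1$ only for $n>4(15m)^5$. For small $n$, and in particular for pairs, part (1) does not improve on (\ref{equ:varju}).
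\end{enumerate}
\end{remark}

\section{Some applications}\label{section:application}

We give one consequence of each part of the theorem. For comparison, the argument below applied to (\ref{equ:varju}) gives the rate $\exp(-cR^{1/(1+A(G))})$, in which the exponent of $R$ is less than $1/2$.

\begin{proposition}\label{prop:equidistribution}
Let $\varepsilon>0$, and let $n$ be large in terms of $G$ and $\varepsilon$. For almost every $t\in G^n$ there is $C_t$ such that
$$\Bigl|\int f\,d\mu_t^{*R}-\int_Gf\Bigr|\le C_t\exp(-R^{1-\varepsilon})\Lip(f)$$
for all $R\ge1$ and all Lipschitz functions $f$ on $G$.
\end{proposition}

\begin{proof}
Take $n$ so large that $1/(1+\alpha)>1-\varepsilon$, and let $t$ satisfy part (1) of the main theorem. We may assume that $\int f=0$, $\Lip(f)=1$ and $R$ is large. Put $\log\lambda:=cR^{1/(1+\alpha)}$, where $c>0$ is so small that $R\gamma_t(\lambda)/4\ge\log\lambda$. Splitting $f$ at the frequency $\lambda$, we get
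$$\|\mu_t^{*R}*f\|\le e^{-R\gamma_t(\lambda)/4}\|f\|+\|\nabla f\|/\lambda\ll_G1/\lambda .$$
By Cauchy--Schwarz, the mean of $\mu_t^{*R}*f$ over $B(\lambda^{-1/m})$ is $O_G(\lambda^{-1/2})$. The function $\mu_t^{*R}*f$ is $1$-Lipschitz, and its value at $1$ is $\int f\,d\mu_t^{*R}$. Hence this value is $O_G(\lambda^{-1/m})$.
\end{proof}

\begin{corollary}\label{cor:gates}
Let $d\ge2$. There are $C,c>0$, depending only on $d$, with the following property. Let $k\ge16$ and $n\ge C(\log\log k)^2$. Then, for $t\in\SU(d)^n$ outside a set of measure at most $e^{-cn}$, we have in operator norm
$$\Bigl\|\int(g\otimes\bar g)^{\otimes k}\,d\mu_t^{*R}(g)-\int(g\otimes\bar g)^{\otimes k}\,dg\Bigr\|\le(3/4)^R
\qquad\text{for all }R\ge1 .$$
\end{corollary}

\begin{proof}
The left side is the maximum of $(1-\gamma_t(\pi)/4)^R$ over the nontrivial constituents $\pi$ of $(g\otimes\bar g)^{\otimes k}$. These have frequency $O_d(k)$. If $C$ is large, part (2) of the main theorem with $\varepsilon=1/2$ gives $\gamma_t(\pi)\ge1$ for all of them.
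\end{proof}

\end{document}
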